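# Suleimanov–Talanov Self-Focusing for the Exact Talanov Cauchy Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Talanov's semicircular pulses collapse in finite time under the dispersionless focusing nonlinear Schrödinger flow. Suleimanov predicted that weak dispersion replaces the collapse by the solution now called the rogue wave of infinite order. Buckingham, Jenkins and Miller proved this for a reflectionless approximation of the unchirped pulse. We prove it for the Cauchy problem itself, for every Talanov pulse with integration constant $E\le0$ that is not initially expanding. This includes the case $E=0$ considered by Suleimanov. The rogue wave carries a definite fraction $\kappa$ of the mass, and $\frac17<\kappa<1$. The reflectionless approximation has $\kappa=1$, so it predicts the time and shape of the focus correctly but not its leading-order amplitude.

## 1. Introduction

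Consider the focusing nonlinear Schrödinger (NLS) equation
$$
i\epsilon\psi_t+\tfrac12\epsilon^2\psi_{xx}+|\psi|^2\psi=0 \tag{1.1}
$$
with $\epsilon>0$ small. Writing $\psi=\rho^{1/2}e^{iS/\epsilon}$ and discarding dispersion gives
$$
\rho_t+(\rho S_x)_x=0,\qquad S_t+\tfrac12S_x^2-\rho=0 .
$$
Talanov [T] found the solutions
$$
\rho=\frac{F\,(w(t)^2-x^2)_+}{w(t)^3},\qquad S_x=\frac{w'(t)}{w(t)}x,\qquad \frac12w'^2-\frac{2F}{w}=E,
$$
with constants $F>0$ and $E$. If $w'(0)\le0$, the width vanishes and the amplitude diverges at a finite time $t^\circ$. For $E=0$, Suleimanov [S] argued formally that the solution of (1.1) is described near the collapse by a special solution $\Psi$ related to the Painlevé-III hierarchy. Bilman, Ling and Miller [BLM] obtained the same function as a limit of rogue waves.

Buckingham, Jenkins and Miller [BJM] proved that $\Psi$ describes the focusing of certain *semiclassical soliton ensembles* [KMM], throughout the NLS hierarchy. They point out two gaps between the NLS case of their theorem and Suleimanov's claim. They treat the unchirped pulse, for which $E<0$, and they replace its Cauchy data by nearby reflectionless data. Because of modulational instability, closeness of the data says nothing about later times.

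Later rigorous work on extremal multisolitons [GMM] and on a lattice analogue [AK] also starts from reflectionless solutions. For the Cauchy problem, the evidence we know of is numerical [DORS, ORS].

In this paper we close both gaps. The comparison is as follows.

| Solution of (1.1) | Talanov pulse | Profile | Fraction of the mass in the focus |
|---|---|---|---|
| Soliton ensemble [BJM] | $E<0$, $w'(0)=0$ | $\Psi$ | $1$ |
| Cauchy problem (Theorem 2.1) | $E\le0$, $w'(0)\le0$ | $\Psi$ | $\kappa\in(\frac17,1)$ |

The loss of mass is caused by weak reflection from the endpoints of the support, which the ensemble omits. Endpoint effects in the semiclassical limit were analyzed for the square barrier by Jenkins and McLaughlin [JM].

Our proof constructs no parametrices. We study subharmonic limits of $\epsilon\log|\mathbf v|$ for solutions $\mathbf v$ of the Lax pair, and determine them by the maximum principle. Such limits are familiar from rational approximation [GR] and value distribution theory, and a theorem of Eremenko and Sodin [ES, EFS] is a key tool. Our comparison function is a genus-zero $g$-function of the kind used in [KMM, BJM].

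**Note.** We obtain neither a closed formula for $\kappa$ nor a rate of convergence. We do not treat $E>0$, initially expanding pulses, or the higher flows.

## 2. Preliminary material and results

### 2.1. The Talanov data

By scaling, every Talanov pulse with $E\le0$ and $w'(0)\le0$ reduces to $F=w(0)=1$ and $w'(0)=-2c$, where $0\le c\le1$. The Cauchy data are then
$$
\psi_0(x)=A(x)e^{-icx^2/\epsilon}\ \ (|x|\le1),\qquad \psi_0(x)=0\ \ (|x|>1),\qquad A(x):=\sqrt{1-x^2}. \tag{2.1}
$$
Put $\mu:=1-c^2$, so that $E=-2\mu$, and
$$
t^\circ=\frac12\int_0^1\sqrt{\frac{w}{1-\mu w}}\,dw\in\Big[\frac13,\frac\pi4\Big],\qquad S^\circ:=c+2\mu t^\circ,\qquad q:=\frac1{2w(t^\circ/2)} .
$$
The pulse of [BJM] is $c=0$, and that of [S] is $c=1$.

### 2.2. The rogue wave of infinite order

**Riemann–Hilbert Problem 2.1.** Given $(X,T)\in\mathbb R^2$, find $\mathbf R(\Lambda)$, analytic for $|\Lambda|\ne1$ and tending to $\mathbb I$ at infinity, whose exterior ($+$) and interior ($-$) boundary values satisfy
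$$
\mathbf R_+=\mathbf R_-\,e^{-i(\Lambda X+\Lambda^2T+2/\Lambda)\sigma_3}\,\mathbf Q^{-1}e^{i(\Lambda X+\Lambda^2T+2/\Lambda)\sigma_3},\qquad \mathbf Q:=\frac1{\sqrt2}\begin{pmatrix}1&-1\\1&1\end{pmatrix}.
$$

This problem is uniquely solvable, and $\Psi(X,T):=2i\lim_{\Lambda\to\infty}\Lambda R_{12}$. One has $\Psi(0,0)=4$ and $\|\Psi(\cdot,0)\|_{L^2}^2=8$; see [BLM, BJM].

### 2.3. Results

**Theorem 2.1 (Suleimanov–Talanov focusing for the Cauchy problem).** *Let $0\le c\le1$, and let $\psi$ solve (1.1) with the data (2.1). There is a constant $\kappa=\kappa(c)$, satisfying*
$$
\tfrac17<1-2(1-q)^2(2+q)\le\kappa<1,
$$
*such that with $\nu:=\kappa/6$,*
$$
\psi\Big(\frac{\epsilon^2}{\nu}X,\ t^\circ+\frac{\epsilon^3}{\nu^2}T\Big)=-ie^{iS^\circ/\epsilon}\,\frac\nu\epsilon\,\big(\Psi(X,T)+o(1)\big)
$$
*as $\epsilon\downarrow0$, uniformly for bounded $(X,T)$.*

No quantization of $\epsilon$ is needed. The limiting profile has mass $8\nu=\kappa\|\psi_0\|_{L^2}^2$. For $E=0$ we have $q=2^{-1/3}$, so $0.76<\kappa<1$.

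**Corollary 2.1 (Failure of the ensemble approximation).** *Let $c=0$ and $\epsilon=1/(2N)$, and let $\widetilde\psi$ be the soliton ensemble of [BJM], whose initial data converge to $\psi_0$ in $L^2$. Then*
$$
\lim_{N\to\infty}\frac{\psi(0,t^\circ)}{\widetilde\psi(0,t^\circ)}=\kappa(0)<1,\qquad \liminf_{N\to\infty}\|(\psi-\widetilde\psi)(\cdot,t^\circ)\|_{L^2}\ge\frac{2}{\sqrt3}\big(1-\sqrt{\kappa(0)}\big).
$$

*Proof.* By [BJM], $\widetilde\psi$ satisfies the formula of Theorem 2.1 with $\nu=\frac16$. This gives the first limit. The second follows from Fatou's lemma in the variable $x/\epsilon^2$ and the triangle inequality. ∎

### 2.4. Jost solutions

Write $\lambda=\xi+i\eta\in\mathbb C_+$ and $[\mathbf u,\mathbf v]:=\det(\mathbf u,\mathbf v)$. Let $\mathbf m^\pm(x,t;\lambda)e^{\pm i\lambda x/\epsilon}$ be the solutions of
$$
\epsilon\mathbf w_x=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix}\mathbf w \tag{2.2}
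$$
with $\mathbf m^-\to\mathbf e_1$ as $x\to-\infty$ and $\mathbf m^+\to\mathbf e_2$ as $x\to+\infty$. They are analytic in $\mathbb C_+$, and $a(\lambda):=[\mathbf m^-,\mathbf m^+]$ is independent of $(x,t)$. Since $|\mathbf m^\pm|$ is monotone in $x$ and $\psi$ is even in $x$,
$$
|\mathbf m^\pm|\le1,\qquad \mathbf m^+(0,t;-\bar\lambda)=\sigma_1\overline{\mathbf m^-(0,t;\lambda)} . \tag{2.3}
$$

**Lemma 2.1.** *For $0\le t\le1$ there is a matrix $\mathbf U(\lambda)$, analytic in $\mathbb C_+$ with determinant $1$, such that*
$$
\mathbf m^\pm(0,t)e^{\pm i\lambda^2t/\epsilon}=\mathbf U\mathbf m^\pm(0,0),\qquad \epsilon\log\|\mathbf U\|\le C(1+|\lambda|)\eta,\qquad \mathbf U(-\bar\lambda)=\sigma_1\overline{\mathbf U(\lambda)}\sigma_1 .
$$

*Proof.* For Schwartz data, conservation of mass gives $x_1\in[0,1]$ with $\int_0^t|\psi(x_1,s)|\,ds\le\|\psi_0\|_{L^2}$. Let $\mathbf U$ be the transfer matrix of the Lax pair along $(0,0)\to(x_1,0)\to(x_1,t)\to(0,t)$. The Hermitian parts of the two Lax matrices have norms at most $\eta$ and $\eta(2|\xi|+|\psi|)$, which gives the bound.

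For the data (2.1), approximate in $L^2$ and use Montel's theorem, together with the continuity in $L^2$ of the flow and of $\mathbf m^\pm$. The symmetry follows from (2.3). ∎

### 2.5. Subharmonic functions

For analytic scalar or vector functions $f=f_\epsilon$, we use two notations:

- $f\preceq u$ means that $\epsilon\log|f|$ is locally uniformly bounded above and $\limsup\epsilon\log|f|\le u$ pointwise.
- $f\simeq u$ means that $\epsilon\log|f|\to u$ in $L^1_{\rm loc}$.

A sequence of subharmonic functions on a domain that is locally uniformly bounded above either tends to $-\infty$ locally uniformly or has a subsequence with a subharmonic $L^1_{\rm loc}$ limit. On a compact set, that subsequence eventually lies below any continuous strict majorant of the limit [Hö, Theorem 4.1.9]. An inequality between subharmonic functions that holds almost everywhere holds everywhere.

Call a triple of functions *balanced* if at each point its maximum is attained at least twice. If $f_1+f_2+f_3=0$ and $f_j\simeq v_j$ with $v_j$ subharmonic, then $(v_1,v_2,v_3)$ is balanced.

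**Lemma 2.2 (Eremenko–Sodin).** *If $(v_1,v_2,v_3)$ is a balanced triple of subharmonic functions, then $\min_{i<j}(v_i+v_j)$ is subharmonic.*

*Proof.* By [ES, EFS], the Riesz charge of the minimum of three differences of subharmonic functions in a plane domain is at least the infimum of the charges of the three pairwise minima. Let $v=\max_jv_j$. Each $\min(v_i,v_j)=v_i+v_j-v$ has charge at least that of $-v$. Hence $v+\min_jv_j$ is subharmonic, and this is the function in the statement. ∎

**Lemma 2.3 (Carleman).** *Let $p_1,p_2,p_3\ge0$ be subharmonic near $\lambda_0$, with $p_ip_j=0$ for $i\ne j$. There is no $c_0>0$ such that all three have mean at least $c_0s$ on every small circle $|\lambda-\lambda_0|=s$.*

*Proof.* Otherwise the angular measures $\omega_j(s)$ of $\{p_j>0\}$ on these circles lie in $(0,2\pi)$, and $\sum1/\omega_j\ge9/(2\pi)$. Carleman's estimate [H, Chapter 8] states that
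$$
\max_{|\lambda-\lambda_0|=s}p_j\le C\exp\Big(-\pi\int_{2s}^{s_0}\frac{ds'}{s'\omega_j(s')}\Big).
$$
The product of the three maxima is therefore $O(s^{9/2})$, a contradiction. ∎

## 3. Semiclassical direct scattering for the Talanov data

Let $\Omega:=\{\xi>0,\ \eta>0\}$. At $t=0$, the substitution $\mathbf w=e^{-icx^2\sigma_3/(2\epsilon)}\mathbf v$ turns (2.2) on $[-1,1]$ into
$$
\epsilon\mathbf v'=\begin{pmatrix}-i(\lambda-cx)&A\\-A&i(\lambda-cx)\end{pmatrix}\mathbf v . \tag{3.1}
$$
We continue $A$ to the plane cut along $\pm[1,\infty)$. If $\mathbf j^\pm$ solve (3.1) with $\mathbf j^-(-1)=\mathbf e_1$ and $\mathbf j^+(1)=\mathbf e_2$, then
$$
\mathbf m^\pm(0,0)=e^{i(\lambda\mp c/2)/\epsilon}\,\mathbf j^\pm(0),\qquad a=e^{2i\lambda/\epsilon}[\mathbf j^-,\mathbf j^+]. \tag{3.2}
$$

### 3.1. Phase integrals

For $\lambda\in\Omega$ put $r:=\sqrt{\lambda^2+\mu}\in\Omega$ and $x_*:=(\lambda^2+1)/(r+c\lambda)$. Then
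$$
R(x)^2:=(\lambda-cx)^2+A(x)^2=(x_*-x)(r+c\lambda+\mu x). \tag{3.3}
$$
The last factor equals $2r+\mu(x-x_*)$. It has positive imaginary part when $\operatorname{Im}x\ge\min(0,\operatorname{Im}x_*)$.

Let $K:=\{cx+is:\ x,s\in\mathbb R,\ x^2+s^2\le1\}$. The turning point $x_*$ is real exactly when $\lambda\in\partial K$. It lies in the upper half-plane for $\lambda\notin K$, and in the lower half-plane for $\lambda$ inside $K$.

Let $I(x):=\int_x^{x_*}R$. Differentiation in $x$ verifies the identity
$$
\frac{\partial}{\partial\lambda}\frac{I(x)}{\lambda^2+\mu}=\frac{(\lambda x-c)R(x)}{(\lambda^2+\mu)^2}.
$$
Integrating it for $I_\pm:=I(\pm1)$, with $R(\pm1)=\lambda\mp c$, gives
$$
I_-+I_+=2t^\circ\lambda^2+S^\circ+c,\qquad I_--I_+=2\lambda-iL,\qquad L(\lambda):=i\lambda\int_0^1\frac{1-s^2}{\lambda^2+\mu s^2}\,ds . \tag{3.4}
$$
The first constant of integration is fixed at $\lambda=c$, where $I_+=0$ and $I_-=4\int_0^1\sqrt{w(1-\mu w)}\,dw=2c+2t^\circ$. The second is fixed at infinity, where $L=2i/(3\lambda)+O(\lambda^{-3})$.

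Define on $\mathbb C_+$ the following continuous functions, all even in $\xi$:
$$
\ell:=\operatorname{Re}L>0,\qquad \Pi:=4t^\circ|\xi|\eta,\qquad \delta:=\ell-2\eta+\Pi,\qquad \Theta:=\ell+\delta .
$$
They are harmonic in $\Omega$ and vanish on $(0,\infty)$. The function $\ell$ is harmonic off the segment $i[0,\sqrt\mu]$. For $\eta\ge\sqrt\mu$ we have
$$
\frac2{3\eta}\le\ell(i\eta)\le\frac1\eta, \tag{3.5}
$$
while for $s=\eta/\sqrt\mu<1$,
$$
\ell(i\eta)=\frac{s+(1-s^2)\operatorname{artanh}s}{\sqrt\mu},\qquad \operatorname{Im}L(i\eta+0)=\frac{\pi(\mu-\eta^2)}{2\mu^{3/2}} . \tag{3.6}
$$

Suppose now that $\lambda\in K\cap\Omega$. By (3.3) there is a branch with $\operatorname{Re}R>0$ in the half-plane $\operatorname{Im}x>\operatorname{Im}x_*$. With this branch set $H(x):=\operatorname{Im}\int_{x_*}^xR$.

The function $H$ increases to $+\infty$ along vertical lines. On the boundary line $x=x_*+s$ we have $\operatorname{Im}R^2=-2s\operatorname{Im}r$, so $H\le0$ there. Thus **each level set $\{H=h\}$ with $h\ge0$ is a graph over the whole real axis**. For real $x$, the derivative $H'(x)$ has the sign of $\xi-cx$. By (3.4),
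$$
H(1)=\delta/2,\qquad H(-1)=\delta/2-\Pi . \tag{3.7}
$$
In particular $\delta<0$ on $\partial K\cap\Omega$, where $x_*=\xi/c<1$.

Let $\mathcal E$ be the component of $\{\lambda\in\Omega:\ \lambda\notin K\text{ or }\delta<0\}$ that contains $\Omega\setminus K$. Then $\partial\mathcal E\cap\Omega$ lies in the interior of $K$, and $\delta=0$ on it. For $c=0$, simply $\mathcal E=\Omega$.

### 3.2. WKB solutions

We use two standard estimates. First, freezing the coefficients on short arcs shows that the transfer matrix of (3.1) along any finite path satisfies
$$
\text{transfer matrix}\ \preceq\int|\operatorname{Im}(R\,dx)| . \tag{3.8}
$$

Second, write $\lambda-cx=R\cos\chi$ and $A=R\sin\chi$, and put $k:=\frac i2\chi'=\dfrac{i(c-\lambda x)}{2AR^2}$. Then
$$
\mathbf v=e^{-i\chi\sigma_1/2}\binom{\varrho}{1}\exp\int_{x_0}^x\Big(\frac{iR}\epsilon+k\varrho\Big) \tag{3.9}
$$
solves (3.1) provided that
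$$
\varrho'=-\frac{2iR}\epsilon\varrho+k(1-\varrho^2). \tag{3.10}
$$
Call a polygonal path from $x_0$, finite or ending in a ray, *progressive* if $R\ne0$ on it and $\operatorname{Im}(R\,dx)/|R\,dx|$ has a positive lower bound. The function $k$ is locally integrable and is $O(1/x)$ at infinity. So on a progressive path the equation
$$
\varrho(x)=-\int_x^{\rm end}\exp\Big(\frac{2i}\epsilon\int_x^sR\Big)\,k(s)\big(1-\varrho(s)^2\big)\,ds
$$
is solved by contraction for small $\epsilon$. The solution satisfies (3.10), and $\sup|\varrho|$ and $\int|k\varrho|$ tend to $0$, locally uniformly in $\lambda$. If $x_0=\pm1$, the inverse square-root singularity of $k$ gives $\varrho(x_0)\sim C(\lambda)\epsilon^{1/2}$ with $C(\lambda)\ne0$.

For $\lambda\in\Omega$, the definition of $R^2$ shows that $\operatorname{Re}R\ne0$ on the imaginary axis. It also shows that $\operatorname{Im}R\neq0$ on the real axis, except at $x=\xi/c\in(0,1)$ when $\lambda\in K$. The following paths are therefore progressive, and each defines a solution (3.9).

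- $\mathbf y$: the path $-1\to0\to i\infty$, with $R(-1)=\lambda+c$ and $\chi(-1)=0$. Thus $[\mathbf j^-,\mathbf y]=1$.
- $\mathbf z$: the path $1\to+\infty$ on the upper edge of the cut, with $R(1)=\lambda-c$ and $\chi(1)=0$. Thus $\mathbf z(1)=(n,1)^\top$, where $n:=\varrho_z(1)$ has exact order $\epsilon^{1/2}$.
- $\tilde{\mathbf y}$: the path $0\to-i\infty$, with $\operatorname{Re}R<0$. The representation (3.9) extends to the whole imaginary axis. If $\lambda\notin K$, it also extends to $[0,1]$, and $\tilde{\mathbf y}(1)$ is proportional to $(1,\tilde n)^\top$ with $\tilde n:=\varrho_{\tilde y}(1)$.

For $\lambda\in\mathbb C_+\setminus K$, the segment $[-1,1]$ is progressive. Applying (3.9) to $\mathbf j^+$ and using (3.2) and (3.4), we get
$$
a(\lambda)=e^{-L(\lambda)/\epsilon}(1+o(1)),\qquad a(\Lambda/\epsilon)\to e^{-2i/(3\Lambda)}\quad(\Lambda\in\mathbb C_+). \tag{3.11}
$$
The second statement holds because $\int_{-1}^1|k|=O(1/\lambda)$.

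We also need the following formula for $\lambda\in\Omega\setminus K$:
$$
[\mathbf y,\mathbf z]=-i\exp\Big(\frac i\epsilon(I_-+I_+)+J_y+J_z\Big),\qquad J_y:=\int_{-1}^{i\infty}k\varrho_y,\quad J_z:=\int_1^{\infty}k\varrho_z . \tag{3.12}
$$
To prove it, note that there is exactly one direction in the first quadrant in which $xR(x)$ is asymptotically real. Between that direction and the imaginary axis, distant vertical rays are progressive for $\mathbf y$. Between it and the real axis, distant horizontal rays are progressive for $\mathbf z$. So we may evaluate the Wronskian from (3.9) at infinity in that direction, where $\varrho_y,\varrho_z\to0$.

The two branches of $R$ there differ by a clockwise circuit around $x_*$, which is a simple pole of $e^{2i\chi}$. Hence $R_y=-R_z$ and $\chi_y-\chi_z=\pi$. This gives (3.12).

### 3.3. Decomposition of the Jost solutions at the focus

From now on $t=t^\circ+O(\epsilon^3)$. Until Section 5, $\mathbf m^\pm$ means $\mathbf m^\pm(0,t;\lambda)$. On $\Omega$ define
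$$
\mathbf Y:=e^{-i(\lambda+c/2+\lambda^2t)/\epsilon}\,\mathbf U\mathbf y(0),\qquad \beta:=-e^{-i(c+2\lambda^2t)/\epsilon}y_1(1),
$$
$$
\beta_1:=-e^{-i(c+2\lambda^2t)/\epsilon}\,\frac{n\,[\tilde{\mathbf y},\mathbf y]}{[\tilde{\mathbf y},\mathbf z]},\qquad \mathbf Z:=\mathbf Y+\frac{\beta_1}a\,\mathbf m^- .
$$
On each compact subset of $\Omega$, the functions $\mathbf Y$, $\beta$ and $1/\beta_1$ are analytic for small $\epsilon$. The identity $\mathbf j^+=-y_1(1)\mathbf j^-+[\mathbf j^-,\mathbf j^+]\mathbf y$ and Lemma 2.1 give
$$
\mathbf m^+=\beta\mathbf m^-+a\mathbf Y,\qquad[\mathbf m^-,\mathbf Y]=[\mathbf m^-,\mathbf Z]=1,\qquad[\mathbf Z,\mathbf Y]=\beta_1/a . \tag{3.13}
$$
"Near the axis" will mean in the part of $\Omega$ lying in some neighborhood of $i(0,\infty)$.

**Proposition 3.1.** *These functions have the following properties.*

- **S1.** $\mathbf Y\preceq C(1+|\lambda|)\eta$ *and* $a\preceq\max(-\ell,\Pi-2\eta)$ *in* $\Omega$.
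- **S2.** $a/\beta_1\simeq-\Theta$ *in* $\mathcal E$.
- **S3.** *In* $\Omega\setminus K$, *with* $\gamma:=ie^{iS^\circ/\epsilon}$,
$$
a\mathbf Z=\mathbf m^+-\gamma e^{-2i\lambda^2(t-t^\circ)/\epsilon}B_0\,\mathbf m^-,\qquad B_0:=\frac{e^{J_y+J_z}}{1-n\tilde n}\to1 .
$$
- **S4.** $\beta\preceq0$ *near the axis.*
- **S5.** *If $\mathbf Y\simeq u_Y$ along a sequence, then $u_Y$ extends to a subharmonic function on $\mathbb C_+$ that is even in $\xi$.*

*Proof.* **S1.** By (3.9), $\mathbf y(0)\preceq0$, so the first bound follows from Lemma 2.1. Off $K$, the second bound follows from (3.11).

In $K$, go vertically from $-1$ to the level $H=\max(0,H(-1))$, follow that level to $\operatorname{Re}x=1$, and go vertically to $1$. By (3.7), the variation of $H$ on this path is $\Pi+\max(0,-\delta)$. Now apply (3.8) and (3.2).

**S2.** Off $K$, (3.9) gives $\beta_1\simeq\Pi-\operatorname{Im}\int_{-1}^1R=\delta$. So S2 holds in $\Omega\setminus K$.

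In $K\cap\mathcal E$, the Wronskian $[\tilde{\mathbf y},\mathbf y]$ has exponential rate $H(-1)-H(0)$. On the imaginary axis, $\tilde{\mathbf y}$ has rate $H-H(0)$. Follow the level $H=0$ from that axis to $\operatorname{Re}x=1$, and then descend to $1$. This gives $\tilde{\mathbf y}(1)\preceq-H(0)-H(1)$, and hence $1/\beta_1\preceq-\delta$ by (3.7).

Together with S1, we have $a/\beta_1\preceq-\Theta$ throughout $\mathcal E$. Every subharmonic limit is thus at most the harmonic function $-\Theta$, with equality off $K$. By the maximum principle, equality holds on all of $\mathcal E$.

**S3.** The identity $[\tilde{\mathbf y},\mathbf z]\mathbf y=[\mathbf y,\mathbf z]\tilde{\mathbf y}+[\tilde{\mathbf y},\mathbf y]\mathbf z$, evaluated at $x=1$, gives
$$
\beta-\beta_1=-e^{-i(c+2\lambda^2t)/\epsilon}\frac{[\mathbf y,\mathbf z]}{1-n\tilde n}.
$$
Insert (3.12) and (3.4), and use (3.13).

**S4.** Off $K$, the preceding formula gives $\beta\preceq\max(0,\delta)$. By (3.5) and (3.6), $\delta<0$ at every point $i\eta$ in the closure of $\Omega\setminus K$.

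In $K$, the solution $\mathbf y$ has rate $H(-1)-H$ on the positive imaginary axis. Follow a high level curve to $\operatorname{Re}x=1$ and descend to $1$. This gives $\mathbf y(1)\preceq H(-1)-H(1)=-\Pi$, so $\beta\preceq0$.

**S5.** Fix a small disk centered at $i\eta_0$, and let $x_0=is_0$ with $s_0$ large. The ray from $x_0$ to $i\infty$ is progressive for all $\lambda$ in the disk. Let $\mathbf y^0$ be the corresponding solution (3.9). Pass to a subsequence along which $\mathbf U\mathbf y^0(0)\simeq u_0$.

The symmetry $\mathbf v\mapsto\sigma_1\overline{\mathbf v(-\bar x;-\bar\lambda)}$ of (3.1) preserves $\mathbf y^0$, up to a factor bounded above and below. By Lemma 2.1, the subharmonic function $u_0$ is therefore even. In $\Omega$ the solutions $\mathbf y$ and $\mathbf y^0$ are proportional, and (3.9) and (3.4) give
$$
u_Y=u_0+\eta+\tfrac12\Pi-\operatorname{Im}\big(I_--I(x_0)\big)=u_0+\operatorname{Im}\big(\tfrac i2L+I(x_0)\big).
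$$
By Schwarz reflection, it suffices to show that $\frac i2L+I(x_0)$ is purely imaginary for $\lambda=i\eta+0$.

If $\eta\ge\sqrt\mu$, then $L$ is real, $x_*$ is imaginary, and $R$ is real between $x_0$ and $x_*$. If $\eta<\sqrt\mu$, integrate along the imaginary axis to $-ic\eta/\mu$ and then horizontally to $x_*$. This gives $\operatorname{Re}I(x_0)=\pi r^2/(4\mu^{3/2})$, which equals $\frac12\operatorname{Im}L$ by (3.6). ∎

The function $B_0$ is known only in a quadrant. The next result replaces it by a function defined on a whole neighborhood of infinity in $\mathbb C_+$. For $r_0$ large and $\alpha_0$ small, put
$$
\mathcal N:=\{\lambda\in\mathbb C_+:|\lambda|>r_0\},\qquad\Sigma:=\{\lambda\in\mathcal N:|\arg\lambda-\tfrac\pi4|<\alpha_0\}.
$$

**Proposition 3.2.** *There is an analytic function $B$ on $\mathcal N$ such that $B=1+O(1/\lambda)$ uniformly in $\epsilon$, and $B-B_0=O(e^{-1/\epsilon})$ on compact subsets of $\Sigma$.*

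The proof is in Appendix A.

## 4. Subharmonic limits

By (2.3), (3.13) and Proposition 3.1, every sequence $\epsilon\to0$ has a subsequence along which
$$
\mathbf m^\pm\simeq u_\pm\ \text{ in }\mathbb C_+,\qquad \mathbf Y\simeq u_Y\ \text{ in }\Omega,\qquad \mathbf Z\simeq u_Z\ \text{ in }\mathcal E .
$$
All these limits are subharmonic. For $u_Z$, this follows from S2 because $(a/\beta_1)\mathbf Z$ is analytic. With $u:=u_-|_\Omega$, the same facts give the following properties.

- **A1.** The triple $(v_1,v_2,v_3):=(u+\Theta,u_Y,u_Z)$ is balanced in $\mathcal E$.
- **A2.** $u\le0$ and $u_Y\le C(1+|\lambda|)\eta$ in $\Omega$, and $u_Z\le\ell$ in $\Omega\setminus K$.
- **A3.** $\Phi:=u+u_Y\ge0$ in $\Omega$, and $D:=\min_{i<j}(v_i+v_j)-\Theta\ge0$ in $\mathcal E$.
- **A4.** The even extension of $u_Y$ is subharmonic in $\mathbb C_+$.

### 4.1. Comparison with a $g$-function

Let $S_3$, $S_1$, $S_2$ be the closed sectors with arguments in $[0,\frac{2\pi}3]$, $[\frac{2\pi}3,\frac{4\pi}3]$, $[\frac{4\pi}3,2\pi]$, in that order. Write $G^\sharp(\lambda):=G(-\bar\lambda)$.

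**Proposition 4.1.** *There are a nonconstant analytic function $W$ on $\Omega$ and a harmonic function $G$ on a domain $\mathcal O\subset\mathbb C_+$, containing $\{\xi\le0\}$, $K\cap\mathbb C_+$ and all large $\lambda$, with the following properties.*

- **G1.** $0<G\le\eta$, *and* $G>G^\sharp$ *in* $\Omega\cap\mathcal O$. *At infinity* $G=\theta_1\ell+O(|\lambda|^{-2})$, *where* $\theta_1:=\frac12(1-q)^2(2+q)<0.213$.
- **G2.** *In* $\Omega\cap\mathcal O$ *we have* $0<\arg W<2\pi$ *and* $\operatorname{Im}W^{3/2}=\Theta-2G$. *The boundary values of $W$ on $(0,\infty)$ are positive.*
- **G3.** $W\notin S_3$ *in* $K\cap\Omega$, *near the axis, and near* $0$. *For large* $\lambda$, $W\notin S_2$.
- **G4.** $2(G+G^\sharp)<2\eta-\Pi$ *in* $K\cap\Omega$. *Near the axis,* $2(G+G^\sharp)<\min(\ell,2\eta-\Pi)$.

The proof is in Appendix B.

**Lemma 4.1.** *Properties A1–A4 imply that $u_Y\le G+G^\sharp$ in $K\cap\Omega$ and near the axis. They also imply that $u\le G^\sharp-G$ and $u_Z\le G+G^\sharp$ for large $\lambda\in\Omega$.*

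*Proof.* Let $d:=|\operatorname{Im}W^{3/2}|$. Put $U_j:=\frac12(\Theta-d)$ where $W\in S_j$, and $U_j:=\frac12(\Theta+d)$ elsewhere. By G2, $U_1=\Theta-G$ in $\Omega\cap\mathcal O$.

Let $\{i,j,l\}=\{1,2,3\}$. On the open set $\{W\notin S_l\}$, the functions $U_i$ and $U_j$ are harmonic, their sum is $\Theta$, and their maximum is $U_l$. By A1, on that set
$$
V:=\max(v_1-U_1,\,v_2-U_2,\,v_3-U_3)=\max(v_i-U_i,\,v_j-U_j).
$$
By G3, the expression with $l=3$ defines $V$ also on $\Omega\setminus\mathcal E$. The zeros of $W$ are removable, so $V$ is subharmonic in $\Omega$. Again by G3,
$$
V=\max(u+G,\ u_Y-G)
$$
in $K\cap\Omega$, near the axis and near $0$. For large $\lambda$, instead, $V=\max(u+G,\ u_Z-G)$.

By A1, A2, G1 and G2, we have $\limsup(V-G^\sharp)\le0$ on $[0,\infty]$. Fix $\varepsilon>0$. Near the axis $u+G-G^\sharp<\varepsilon$, so there
$$
\max(V-G^\sharp,\varepsilon)=\max(u_Y-G-G^\sharp,\varepsilon).
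$$
By A4, the even extension of the left side is subharmonic in $\mathbb C_+$. The maximum principle bounds it by $\varepsilon$. Hence $V\le G^\sharp$, which gives all three inequalities. ∎

**Lemma 4.2.** *The limits also satisfy:*

- **A5.** *The even extension of $u$ is subharmonic in $\mathbb C_+$.*

*Proof.* Near the axis, Lemma 4.1, G4 and A3 give $\max(-\ell,\Pi-2\eta)+u_Y<-u_Y\le u$. By (3.13), S1 and S4, it follows that $u_+\le u_-$ there. By (2.3), $u_+(\lambda)=u_-(-\bar\lambda)$. So the even extension of $u$ equals $\max(u_+,u_-)$ in a neighborhood of $i(0,\infty)$. ∎

### 4.2. Rigidity

Call a triple $(u,u_Y,u_Z)$ of subharmonic functions *admissible* if it satisfies A1–A5. The componentwise maximum of two admissible triples is admissible.

**Proposition 4.2.** *Every admissible triple has $D\equiv0$.*

*Proof.* We use even extensions throughout. Let $f:=u_Y-u-\Theta$. By A1, $D=\Phi$ wherever $f\ne0$.

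On $\partial\mathcal E\cap\Omega$ we have $\delta=0$, and so $\Theta=2\eta-\Pi$. Near this set, A3, Lemma 4.1 and G4 give $f\le2u_Y-\Theta<0$. Put $D:=\Phi$ on $\Omega\setminus\mathcal E$. By Lemma 2.2, $D$ is then subharmonic in all of $\Omega$.

If $\mu>0$, let $g$ be a small positive multiple of the Green function of $\mathbb C_+$ with pole $i\sqrt\mu$. If $\mu=0$, let $g=0$. The function $\max(D,\Phi-\Pi)$ is subharmonic in $\Omega$ and at most $\Phi$. By A1 and A2, it is at most $2\ell$ for large $\lambda$. The maximum principle gives
$$
\max(D,\Phi-\Pi)-g\le\tfrac2\pi M\arg\lambda\ \text{ in }\Omega,\qquad M:=\max\Big(0,\ \sup_{\eta>0}(\Phi-g)(i\eta)\Big). \tag{4.1}
$$
It suffices to prove that $M=0$, since $g$ can then be sent to $0$.

Suppose that $M>0$. Since $\Phi(i\eta)\to0$ as $\eta\to0$ or $\infty$, the supremum is attained at a point $\lambda_0=i\eta_0$, and $\eta_0\ne\sqrt\mu$. Define
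$$
\widetilde\Phi:=\begin{cases}\Phi-\Pi-f=2(u+\ell-\eta),&\eta_0>\sqrt\mu,\\[2pt] \Phi-\Pi+f=2(u_Y-\ell-\Pi+\eta),&\eta_0<\sqrt\mu .\end{cases}
$$
This function is subharmonic near $\lambda_0$. In the first case, use A5. In the second, use A4 and note that by (3.6), $\partial_\xi(-\ell-\Pi)=(\pi\mu^{-3/2}-4t^\circ)\eta\ge0$ at $\xi=0+$.

Near $\lambda_0$, the right side of (4.1) is at most $M-c_0|\xi|$ for some $c_0>0$. Consider the subharmonic functions
$$
p:=(\Phi-g-M+c_0|\xi|)_+,\qquad\tilde p:=(\widetilde\Phi-g-M+c_0|\xi|)_+ .
$$
Inequality (4.1) has three consequences:

- $p\le\Pi$, so $p$ vanishes on the axis.
- Off the axis, $p>0$ implies $\Phi>D$, and hence $f=0$.
- Off the axis, $\tilde p>0$ implies $\widetilde\Phi>\Phi-\Pi$, and hence $f\ne0$.

Therefore $p\mathbb 1_{\xi>0}$, $p\mathbb 1_{\xi<0}$ and $\tilde p$ are subharmonic, and their pairwise products vanish.

The sub-mean inequality for $\Phi-g$ shows that $p$ has mean at least $2c_0s/\pi$ on $|\lambda-\lambda_0|=s$. By evenness, half of this comes from each side of the axis. Since $p\le C|\xi|$, the set $\{f=0\}$ has positive lower density at $\lambda_0$.

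Subharmonic functions are approximately continuous where they are finite, so $f(\lambda_0)=0$. Hence $\widetilde\Phi(\lambda_0)=\Phi(\lambda_0)$, and $\tilde p$ also has circular means at least $2c_0s/\pi$. This contradicts Lemma 2.3. ∎

### 4.3. The constant $\kappa$

For $v\le0$ subharmonic in $\mathcal N$ and $s>r_0$, set
$$
\sigma_s[v]:=-\frac{3s}\pi\int_0^\pi v(se^{i\varphi})\sin\varphi\,d\varphi .
$$
Compare $v$ in $|\lambda|>s$ with the harmonic extension of its values on $|\lambda|=s$ that vanishes on $\mathbb R$. This shows that $\sigma_s[v]$ is nondecreasing in $s$. Let $\sigma[v]$ be its limit. Then $\sigma$ is additive and $\sigma[-\ell]=1$. Moreover,
$$
v\le-\alpha\ell+O(|\lambda|^{-2})\ \text{ in }\Sigma\quad\Longrightarrow\quad\sigma[v]\ge\alpha . \tag{4.2}
$$
Indeed, the ray $\arg\lambda=\pi/4$ splits $\mathcal N$ into two sectors of opening at most $3\pi/4$. The maximum principle in each gives $v+\alpha\ell\le C|\lambda|^{-5/4}$.

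On $\mathcal N$ define
$$
\hat{\mathbf m}:=\mathbf m^+-\gamma e^{-2i\lambda^2(t-t^\circ)/\epsilon}B\,\mathbf m^-,
$$
and refine the subsequence so that $\hat{\mathbf m}\simeq\hat u\le0$.

**Proposition 4.3.** *There is a number $\theta\in(0,2\theta_1]$, depending only on $c$, such that $\sigma[u_-]=\theta$ and $\sigma[\hat u]=1-\theta$ for every such subsequence.*

*Proof.* Since $[\mathbf m^-,\hat{\mathbf m}]=a$, we have $u_-+\hat u\ge-\ell$. Hence
$$
\sigma[u_-]+\sigma[\hat u]\le1 .
$$

Take $r_0$ so large that $\Theta>2\ell$ and $\ell<1$ in $\Sigma$. For any admissible triple, A2 and A3 give $0\le-u\le u_Z\le\ell$ in $\Sigma$. Thus $v_3<v_1$ there, so $v_1=v_2$ and $D=u+u_Z$.

Let primes denote the limits along a second subsequence, possibly the same one. Proposition 4.2, applied to the maximum of the two triples, gives $u'+u_Z\le0$ in $\Sigma$. By S3 and Proposition 3.2, $\hat u\le u_Z-\ell$ in $\Sigma$. So $u'_-+\hat u\le-\ell$ there, and (4.2) yields
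$$
\sigma[u'_-]+\sigma[\hat u]\ge1 .
$$
The two displayed inequalities show that $\theta:=\sigma[u_-]$ is independent of the subsequence and that $\sigma[\hat u]=1-\theta$.

By Lemma 4.1, $\hat u\le G+G^\sharp-\ell$ in $\Sigma$. Then G1 and (4.2) give $1-\theta\ge1-2\theta_1$. Finally, $u_-\le G^\sharp-G<0$ for large $\lambda\in\Omega$. Hence $\theta\ge\sigma_s[u_-]>0$. ∎

We define $\kappa:=1-2\theta$. Then $\frac17<1-4\theta_1\le\kappa<1$, as asserted in Theorem 2.1.

## 5. Dispersive regularization of the collapse

We now prove Theorem 2.1. Take any sequence $\epsilon\to0$ and points $x=\epsilon^2X_\epsilon$, $t=t^\circ+\epsilon^3T_\epsilon$ with $(X_\epsilon,T_\epsilon)\to(X,T)$. It suffices to show that, along a subsequence,
$$
-\gamma^{-1}\epsilon\psi(x,t)\to\nu\Psi(\nu X,\nu^2T). \tag{5.1}
$$
Put $\Lambda:=\epsilon\lambda$ and $\vartheta:=\Lambda X+\Lambda^2T$.

**Estimates for large $\Lambda$.** The function $\phi(X',T'):=\epsilon\psi(\epsilon^2X',\epsilon^3T')$ solves (1.1) with $\epsilon=1$. Its initial data are bounded in $H^{3/4}$: we have $\|\psi_0\|_{H^{3/4}}=O(1/\epsilon)$, and the rescaling preserves the $L^2$ norm and multiplies the $\dot H^{3/4}$ norm by $\epsilon^{3/2}$.

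Koch and Tataru [KT] proved that, for $s>-\frac12$, a bound on the $H^s$ norm of the data gives a bound on the $H^s$ norm of the solution for all time. Hence $\phi$ is bounded in $C^{1/4}(\mathbb R)$, uniformly in $\epsilon$ and $T'$.

In the rescaled variables, with $\Lambda=is$, equation (2.2) reads
$$
m_1^+(X')=-\int_{X'}^\infty e^{-2s(X''-X')}\phi\,m_2^+\,dX'',\qquad m_2^+(X')=1+\int_{X'}^\infty\bar\phi\,m_1^+\,dX'' .
$$
Young's inequality gives $\|m_1^+\|_{L^2}\le C/s$, and hence $|m_2^+-1|\le C/s$. The same argument applies to $\mathbf m^-$. For $s\ge1$, uniformly in $\epsilon$, we obtain
$$
(\mathbf m^-,\mathbf m^+)=\mathbb I+O(s^{-1}),\qquad2i\Lambda m_1^+=\epsilon\psi(x,t)+O(s^{-1/4}). \tag{5.2}
$$

**The limiting matrix.** Let $\mathbf E:=\operatorname{diag}(-\gamma^{-1},1)$. By Montel's theorem, we may assume that
$$
\mathbf E\,(\mathbf m^-,\mathbf m^+)(x,t;\Lambda/\epsilon)\,\mathbf E^{-1}\to\mathbf M(\Lambda)
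$$
locally uniformly in $\mathbb C_+$. The columns of $\mathbf M$ have norm at most $1$, and $\det\mathbf M=e^{-2i/(3\Lambda)}$ by (3.11). Its boundary values on $\mathbb R\setminus\{0\}$ are therefore unitary.

The reflection $\mathbf M(\Lambda)=\mathbf M(\bar\Lambda)^{-\dagger}$ continues $\mathbf M$ analytically to $\mathbb C\setminus\{0\}$, and the continuation is bounded at infinity. By (5.2),
$$
\mathbf M(\infty)=\mathbb I,\qquad-\gamma^{-1}\epsilon\psi(x,t)\to2i\lim_{\Lambda\to\infty}\Lambda M_{12}. \tag{5.3}
$$

**Estimates for small $\Lambda$.** The vector $\hat{\mathbf m}$ is bounded by a constant in the half-annulus $r_0<|\lambda|\le2/\epsilon$. Fix $s>r_0$. Let $h\le0$ be a continuous function of compact support on the open semicircle $|\lambda|=s$, with $h>\hat u$ on its support. Extend $h$ to a bounded harmonic function in $|\lambda|>s$ that vanishes on $\mathbb R$. Then
$$
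h=-\tfrac23\sigma_s[h]\,\eta/|\lambda|^2+O(|\lambda|^{-2}),\qquad 0\le\sigma_s[h]\le1.
$$
For small $\epsilon$, the maximum principle gives $\epsilon\log|\hat{\mathbf m}|\le h+C\epsilon$ in $s<|\lambda|<2/\epsilon$, with $C$ independent of $s$ and $h$. By Proposition 4.3, $\sigma_s[h]$ can be made arbitrarily close to $1-\theta$.

The same reasoning applies to $\mathbf m^-$, with $\theta$ in place of $1-\theta$. For $\Lambda\in\mathbb C_+$ with $|\Lambda|\le1$, we conclude that
$$
\limsup|\hat{\mathbf m}(\Lambda/\epsilon)|\le C\big|e^{-2i(1-\theta)/(3\Lambda)}\big|,\qquad\limsup|\mathbf m^-(0,t;\Lambda/\epsilon)|\le C\big|e^{-2i\theta/(3\Lambda)}\big|. \tag{5.4}
$$

**Identification of the limit.** Set $\mathbf N:=e^{i/(3\Lambda)}\mathbf Me^{-i\vartheta\sigma_3}$. This matrix has determinant $1$ and satisfies $\mathbf N(\Lambda)=\mathbf N(\bar\Lambda)^{-\dagger}$. The sum of its columns is $e^{i/(3\Lambda)}$ times the limit of
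$$
\mathbf E\big(\mathbf m^+(x,t)e^{i\vartheta}-\gamma\,\mathbf m^-(x,t)e^{-i\vartheta}\big).
$$
The transfer matrix of (2.2) from $0$ to $x$ is bounded for $|\Lambda|\le1$, and $2\nu=(1-2\theta)/3>0$. So (5.4) shows that, in the upper half of the unit disk, the first column of $\mathbf{NQ}$ is $O(|e^{-2i\nu/\Lambda}|)$ and the second is $O(|e^{2i\nu/\Lambda}|)$.

Thus $\mathbf{NQ}e^{2i\nu\sigma_3/\Lambda}$ is bounded there. By symmetry it is also bounded in the lower half of the disk, so it is analytic at $0$. Define
$$
\mathbf R:=\begin{cases}\mathbf N\,e^{i(\vartheta+2\nu/\Lambda)\sigma_3},&|\Lambda|>\nu,\\ \mathbf N\mathbf Q\,e^{i(\vartheta+2\nu/\Lambda)\sigma_3},&|\Lambda|<\nu .\end{cases}
$$
As a function of $\Lambda/\nu$, this matrix solves Riemann–Hilbert Problem 2.1 at the point $(\nu X,\nu^2T)$. By uniqueness, $2i\lim\Lambda M_{12}=\nu\Psi(\nu X,\nu^2T)$. Together with (5.3), this proves (5.1) and completes the proof of Theorem 2.1. ∎

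## Appendix A. Proof of Proposition 3.2

Let $\hat\varrho(x)$ be the value at $x$ of the solution of (3.10) that vanishes at $s(x):=x+i/R(x)$, continued along the segment from $s(x)$ to $x$. Do this with each of the branches belonging to $\mathbf y$, $\mathbf z$ and $\tilde{\mathbf y}$. We will replace $\varrho$ by $\hat\varrho$ in the definition of $B_0$.

For $\lambda\in\mathcal N$, define a path $\Gamma_y$ from $x_0=-1$ and a path $\Gamma_z$ from $x_0=1$ as follows. Go straight to $x_0+2i/\lambda$. Then follow the circle $|x-x_0|=2/|\lambda|$ to the ray $x_0+e^{\pm i\pi/4}\lambda\mathbb R_+$, with the upper sign for $\Gamma_y$. Then follow that ray to infinity. At $\arg\lambda=\pi/4$, use the short arcs and the branches of Section 3.2. Continue the arcs and the branches of $A$ and $R$ continuously over $\mathcal N$.

These paths stay away from $-x_0$. Since $R^2=1+(\lambda-(1+c)x)(\lambda+(1-c)x)$, we have on and near them
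$$
|R|^2\ge\frac{|\lambda|(|\lambda|+|x|)}C,\qquad\Big|\frac{R'}{R^2}\Big|\le\frac C{|\lambda|^2},\qquad|k|\le C\,\frac{1+|x-x_0|^{-1/2}}{|\lambda|+|x|}.
$$
For $r_0$ large, each segment from $x$ to $s(x)$ is therefore progressive. It meets $x_0$ only if $x=x_0$, and $\operatorname{Im}\int_x^{s(x)}R\ge\frac12$. The integral equation of Section 3.2 gives $|\hat\varrho|\le C/(|\lambda|+|x|)$, uniformly in $\epsilon$. The same bound holds for $\hat\varrho_{\tilde y}(1)$. Hence
$$
B:=\frac{\exp\big(\int_{\Gamma_y}k\hat\varrho_y+\int_{\Gamma_z}k\hat\varrho_z\big)}{1-\hat\varrho_z(1)\hat\varrho_{\tilde y}(1)}=1+O(1/\lambda).
$$
The function $\hat\varrho$ is analytic in $(x,\lambda)$. By Cauchy's theorem, the paths may be held locally fixed as $\lambda$ varies, so $B$ is analytic in $\mathcal N$.

Now let $\lambda$ range over a compact subset of $\Sigma$. The estimates above persist while $\Gamma_y$ and $\Gamma_z$ are deformed into the progressive paths of Section 3.2. They also hold for $\hat\varrho_{\tilde y}$ on the progressive path $1\to0\to-i\infty$.

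Differentiating with respect to the initial point shows that $\hat\varrho$ satisfies (3.10) with the additional term
$$
-s'(x)\,k(s(x))\exp\int_x^{s(x)}\Big(\frac{2iR}\epsilon+2k\varrho^x\Big)=O\Big(\frac{e^{-1/\epsilon}}{1+|x|}\Big),
$$
where $\varrho^x$ is the solution on the segment. On each of the three paths, $\hat\varrho-\varrho$ therefore solves a linear equation with this source and with coefficient $-2iR/\epsilon-k(\hat\varrho+\varrho)$. It vanishes at infinity.

Integrating along the progressive path gives $|\hat\varrho-\varrho|\le Ce^{-1/\epsilon}/(1+|x|)$. Hence $B-B_0=O(e^{-1/\epsilon})$. ∎

## Appendix B. Proof of the properties of $G$ and $W$

The construction uses the Talanov pulse of twice the mass, at time $t^\circ$ before its own collapse. Put $b:=\sqrt{2q-\mu}$.

**Elementary bounds.** We claim that
$$
0.595<q<0.8,\qquad bq\ge c,\qquad q^{-1}-1\le\min\big(0.68,\ \tfrac78(1-2ct^\circ)\big). \tag{B.1}
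$$
The width $w(t^\circ/2)$ is the median of the density proportional to $\sqrt{w/(1-\mu w)}$ on $(0,1)$, so it increases with $\mu$. For $\mu=0$ it equals $2^{-2/3}$. For $\mu=1$ it is less than $0.84$, because $\arcsin\sqrt{0.84}-\sqrt{0.84\cdot0.16}>0.79>\pi/4$. This gives the bounds on $q$ and the bound $0.68$.

At width $w$, the time remaining until collapse, multiplied by $|w'|/w$, equals
$$
\int_0^1\sqrt{\frac{s(1-\mu w)}{1-\mu ws}}\,ds,
$$
which is nonincreasing in $w$. Its values at $t=0$ and $t=t^\circ/2$ are $2ct^\circ$ and $2bqt^\circ$. Hence $bq\ge c$.

Since $w''\le-2$, we have $q^{-1}-1\le1-2ct^\circ-\frac12(t^\circ)^2$. Jensen's inequality, with the density $\frac32\sqrt w$, gives $1/t^\circ\le\sqrt{3.6+5.4c^2}\le2+c$. Therefore $1-2ct^\circ\le\frac{2-c}{2+c}\le4(t^\circ)^2$, and (B.1) follows.

**Definition of $G$ and proof of G1.** Let $\hat\rho(x):=2q(1-x^2)$ and $\hat R^2:=(\lambda-bx)^2+\hat\rho(x)$. Then $\hat R/\sqrt{2q}$ is the function $R$ of Section 3.1, with $(\lambda,c)$ replaced by $(\lambda,b)/\sqrt{2q}$. Let $\hat x_*$, $\hat H$ and $\hat K$ be the corresponding objects, with $\hat K$ regarded as a set in the $\lambda$-plane. The set $K$ lies in the interior of $\hat K$. Define
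$$
G(\lambda):=\frac1q\int_q^1\big(\eta-|\operatorname{Im}\hat R(x)|\big)\,dx,\qquad\mathcal O:=\mathbb C_+\setminus\{\lambda\in\hat K:\xi\ge bq\}.
$$
For $\lambda\in\mathcal O$, $\operatorname{Im}\hat R$ does not vanish on $[q,1]$, so $G$ is harmonic. By (B.1), $\mathcal O$ contains $K\cap\mathbb C_+$.

Write $|\operatorname{Im}\hat R|=\eta/\varsigma$ and $p:=|bx-\xi|$. Separating real and imaginary parts gives
$$
(\varsigma^2-1)(p^2+\eta^2/\varsigma^2)=\hat\rho . \tag{B.2}
$$
Thus $\varsigma>1$, and $\varsigma$ decreases as $p$ increases. These facts, the expansion $\hat R=\lambda-bx+\hat\rho/(2\lambda)+O(\lambda^{-2})$, and (B.1) give G1.

**Proof of G2 and G3.** As in (3.3), $\hat R^2=(\hat x_*-x)P(x)$ with $P(x):=\sqrt{2q}\,r+b\lambda+\mu x$. Both $P(q)$ and $P(\hat x_*)=2\sqrt{2q}\,r$ lie in $\Omega$. Define
$$
W:=(\hat x_*-q)\,\mathcal J^{2/3},\qquad\mathcal J:=\frac2q\int_0^1\sqrt{s\,P\big(\hat x_*-s(\hat x_*-q)\big)}\,ds .
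$$
Then $0<\arg\mathcal J^{2/3}<\pi/6$ and $W^{3/2}=\frac2q\int_q^{\hat x_*}\hat R$. Also $W>0$ for $\lambda>0$.

If $\lambda\notin\hat K$, then $\operatorname{Im}\hat x_*>0$. So $0<\arg W<7\pi/6$, and $W\notin S_2$.

If $\lambda\in\hat K$ and $\xi<bq$, take $\arg(\hat x_*-q)\in[\pi,2\pi]$. Then $\pi<\arg W<13\pi/6$, and $\operatorname{Im}W^{3/2}$ is a positive multiple of $\hat H(q)$. We claim that $\arg W<2\pi$. This is clear if $\operatorname{Re}\hat x_*\le q$. Otherwise, since $\hat H$ decreases on $[\xi/b,\infty)$, we have $\hat H(q)>\hat H(\operatorname{Re}\hat x_*)\ge0$, which forces the claim. So $W\notin S_3$ for these $\lambda$.

In particular, $\operatorname{Im}W^{3/2}$ is harmonic on the connected set $\Omega\cap\mathcal O$. For the rescaled problem, the collapse time is $(2q)^{3/2}t^\circ/2$, and $L$ becomes $\sqrt{2q}\,L(\lambda)$. Therefore (3.4) gives, for large $\lambda$,
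$$
\frac2q\operatorname{Im}\int_1^{\hat x_*}\hat R=2\ell-\frac{2\eta}q+\Pi .
$$
Adding $\frac2q\int_q^1\operatorname{Im}\hat R=2\eta(q^{-1}-1)-2G$ gives $\operatorname{Im}W^{3/2}=\Theta-2G$. By harmonic continuation this holds on $\Omega\cap\mathcal O$, which proves G2.

For G3, it remains to consider the points $i\eta$ with $\eta>1$. There $\Theta=2(\ell-\eta)<0$ by (3.5). So $\operatorname{Im}W^{3/2}<0$ nearby, and $W$ lies in the interior of $S_1$.

**Proof of G4.** Let $0\le\xi\le c$ and $p_\pm:=bx\pm\xi\ge0$. By (B.2), $1/\varsigma\ge p/\sqrt{p^2+\hat\rho}$. Jensen's inequality, with weights $p_\pm/(2bx)$, gives
$$
\sum_\pm\frac{p_\pm}{\sqrt{p_\pm^2+\hat\rho}}\ge\frac{2bx}{\sqrt{2q+3c^2-\mu x^2}} .
$$
The mean of the right side over $[q,1]$ is $2(1+q)/(\sqrt{\alpha_1}+\sqrt{\alpha_2})$. Here, by (B.1),
$$
\alpha_1:=\frac{2q-q^2+(3+q^2)c^2}{2q-1+c^2}\le4.41,\qquad\alpha_2:=1+\frac{3c^2}{b^2}\le1+3q^2\le0.95^2(1+q)^2 .
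$$
The mean is thus at least $2/(2.1/1.595+0.95)>\frac78$. Hence
$$
G+G^\sharp\le\tfrac98(q^{-1}-1)\eta<(1-2ct^\circ)\eta\le\eta-\tfrac12\Pi . \tag{B.3}
$$
By continuity, it remains to prove $4G<\ell$ on the imaginary axis. There (B.3) and (B.1) give $4G\le1.53\,\eta$.

On the axis we also have $\hat\rho/p^2\le\frac{2(1-q^2)}{q(2q-1)}<12$. So (B.2) yields
$$
\frac{2\eta(\eta-\eta/\varsigma)}{\hat\rho}=\frac{2\varsigma}{1+\varsigma}\Big(1-\frac{(\varsigma^2-1)p^2}{\hat\rho}\Big)\le\sqrt\varsigma\,\frac{13-\varsigma^2}{12}<1.11 .
$$
Integrating gives $4G\le1.11\cdot8\theta_1/(3\eta)<0.64/\eta$.

On the other hand, $\ell(i\eta)\ge\min(1.6\,\eta,\ 0.64/\eta)$. For $\eta\ge\sqrt\mu$ this follows from (3.5). For $s=\eta/\sqrt\mu<1$, formula (3.6) gives
$$
\ell(i\eta)\ge\frac{\eta(2-s^2)}\mu=\frac{s^2(2-s^2)}\eta .
$$
Use the first form if $s^2\le0.4$ and the second otherwise. This proves G4. ∎

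## References

- [AK] J. Adriazola and P. G. Kevrekidis, *An infinite-order Ablowitz–Ladik soliton*, arXiv:2612.08515.
- [BLM] D. Bilman, L. Ling and P. D. Miller, *Extreme superposition: rogue waves of infinite order and the Painlevé-III hierarchy*, Duke Math. J. 169 (2020).
- [BJM] R. J. Buckingham, R. M. Jenkins and P. D. Miller, *Suleimanov–Talanov self-focusing and the hierarchy of the focusing nonlinear Schrödinger equation*, arXiv:2507.01393.
- [DORS] F. Demontis, G. Ortenzi, G. Roberti and M. Sommacal, *Rogue wave formation scenarios for the focusing nonlinear Schrödinger equation with parabolic-profile initial data on a compact support*, Phys. Rev. E 108 (2023).
- [EFS] A. Eremenko, B. Fuglede and M. Sodin, *On the Riesz charge of the lower envelope of δ-subharmonic functions*, Potential Anal. 1 (1992), 191–204.
- [ES] A. Eremenko and M. Sodin, *Distribution of values of meromorphic functions and meromorphic curves from the standpoint of potential theory*, Algebra i Analiz 3 (1991), no. 1.
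- [GMM] A. Gkogkou, G. Mazzuca and K. D. T-R McLaughlin, *Painlevé universality classes for the maximal amplitude solution of the focusing nonlinear Schrödinger equation with randomness*, arXiv:2602.05101.
- [GR] A. A. Gonchar and E. A. Rakhmanov, *Equilibrium distributions and degree of rational approximation of analytic functions*, Mat. Sb. 134 (1987).
- [H] W. K. Hayman, *Subharmonic Functions*, Vol. 2, Academic Press, 1989.
- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
- [JM] R. Jenkins and K. D. T-R McLaughlin, *Semiclassical limit of focusing NLS for a family of square barrier initial data*, Comm. Pure Appl. Math. 67 (2014).
- [KMM] S. Kamvissis, K. D. T-R McLaughlin and P. D. Miller, *Semiclassical Soliton Ensembles for the Focusing Nonlinear Schrödinger Equation*, Ann. of Math. Stud. 154, 2003.
- [KT] H. Koch and D. Tataru, *Conserved energies for the cubic nonlinear Schrödinger equation in one dimension*, Duke Math. J. 167 (2018); arXiv:1607.02534, Corollary 1.2.
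- [ORS] G. Ortenzi, G. Roberti and M. Sommacal, *Talanov dynamics and chirp-controlled rogue-wave formation for the vector nonlinear Schrödinger equation*, arXiv:2611.08786.
- [S] B. I. Suleimanov, *Effect of a small dispersion on self-focusing in a spatially one-dimensional case*, JETP Lett. 106 (2017).
- [T] V. I. Talanov, *Self-focusing of wave beams in nonlinear media*, JETP Lett. 2 (1965).
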